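\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vphi}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\hth}{\hat{\theta}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\bin}{{\bf in}}

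\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Quasi-regularity of stable degenerations of symplectic singularities and hyperk\"ahler cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the normalized volume of any symplectic singularity is minimized by a Koll\'ar component, along which the symplectic form has weight $1$ or $2$. Moreover, the regular part of the K-polystable degeneration is a hyperk\"ahler cone with a global $\Sp(1)$-action. This answers questions of Namikawa-Odaka and Xu-Zhuang, with no assumption on resolutions, smoothings or the singular locus. The main step is to show that almost every flat complex line tangent to the quaternionic orbits avoids the singular locus of the Ricci-flat cone.
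\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $x\in X$ be a symplectic singularity of dimension $2n$ in the sense of Beauville \cite{Bea00}. Thus $X$ is a normal complex variety, and $X^\reg$ carries a closed non-degenerate algebraic $2$-form $\omega$ that extends to any resolution. Kaledin conjectured that such a germ is formally conical: it comes from an affine variety with a contracting $\bC^*$-action for which the symplectic form is homogeneous. The standard examples, such as quotient singularities and Slodowy slices, have a stronger property. They are hyperk\"ahler cones, and the symplectic form has weight $1$ or $2$ for a distinguished effective $\bC^*$-action. In this paper we study whether this is a general phenomenon.

Local K-stability provides a candidate for the action. Since $X$ is klt, Li's normalized volume $\hvol(v)=A_X(v)^{2n}\vol(v)$ (see \cite{Li18}) has a minimizer $v$ among the valuations centered at $x$, and $v$ is unique up to rescaling. It determines two degenerations, first found in the metric setting by Donaldson-Sun \cite{DS17}:
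\begin{enumerate}
\item The germ degenerates to a K-semistable Fano cone $(X_0,\xi)$, with $X_0=\Spec\gr_v\mathcal{O}_{X,x}$. The vector field $\xi$ generates a torus whose rank is the rational rank of $v$.
\item The cone $(X_0,\xi)$ degenerates to a unique K-polystable Fano cone $(Y,\xi)$, which carries a Ricci-flat K\"ahler cone metric.
\end{enumerate}
Namikawa-Odaka \cite{NO25} introduced this picture into the study of symplectic singularities. When the Donaldson-Sun theory is available, for instance on smoothable projective symplectic varieties, they proved that the degenerations are symplectic, and they used Poisson deformation theory to identify them with the original germ. In \cite{XZ26b} the first degeneration was shown to be symplectic in general, which gives Kaledin's conjecture.

For a general klt singularity the torus can have rank greater than one, and the local volume can be irrational. For symplectic singularities the following is expected. The first part goes back to \cite{NO25}, and both parts are posed as a problem by Xu-Zhuang \cite[section 3.1]{XZ26a}.

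\begin{conj}\label{conj-main}
Let $x\in X$ be a symplectic singularity of dimension $2n$.
\begin{enumerate}
\item The minimizer of the normalized volume is given by a Koll\'ar component $E$.
\item $A_X(E)=n$ or $A_X(E)=2n$.
\end{enumerate}
\end{conj}

Namikawa-Odaka obtained the rank one statement in their metric setting under additional hypotheses. To our knowledge the conjecture was otherwise known only for particular classes of examples. We prove it in general.

\begin{thm}\label{thm-main}
Let $x\in X$ be a symplectic singularity of dimension $2n$, and let $v$ be the minimizer of the normalized volume, scaled so that $A_X(v)=2n$. Then $v$ takes integer values. More precisely, there are a Koll\'ar component $E$ and $w\in\{1,2\}$ such that
\[
v=\frac{2}{w}\,\ord_E,\qquad A_X(E)=wn,
\]
and $X_0$ has a symplectic form of weight $w$ for the grading by $\ord_E$.
\end{thm}

The integrality comes from the geometry of the second degeneration.

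\begin{thm}\label{thm-HK}
Let $(Y,\xi)$ be the K-polystable degeneration of a symplectic singularity, with vertex $o$. Then the Ricci-flat K\"ahler cone metric on $Y^\reg\setminus\{o\}$ is hyperk\"ahler. The Reeb flow extends to an isometric action of $\Sp(1)$ on $Y^\reg\setminus\{o\}$ that rotates the complex structures.
\end{thm}

\begin{cor}\label{cor-main}
Let $x\in X$, $v$ and $E$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item The local volume $\hvol(x,X)$ is rational.
\item The Koll\'ar component $E$ is a contact Fano variety in the orbifold sense.
\item For odd $k$, the degree $k$ part of $\gr_v\mathcal{O}_{X,x}$ has even dimension.
\item The germ $x\in X$ is formally isomorphic to a conical symplectic variety whose symplectic form has weight $1$ or $2$.
\end{enumerate}
\end{cor}

Part 4 uses the rigidity theorem of \cite{NO25}. The problem in \cite{XZ26a} also asks whether $X_0$ is already K-polystable, and we do not address that question.

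Let us explain the proof. When $Y$ has an isolated singularity, there is a classical argument, which is also the idea behind \cite{NO25}. A Bochner formula shows that the symplectic form is parallel, so the link is 3-Sasakian. Its three Reeb fields integrate to an action of $\Sp(1)$, and therefore the weights are integers (see \cite{Swa91,BG08}). In general the regular part of the link is incomplete, and both the Bochner formula and the integration of vector fields need justification.

The second difficulty is a real one. Pull back the flat metric of $\bC^2$ by $(z_1,z_2)\mapsto(z_1^k,z_2)$. Away from $\{z_1=0\}$ this is a hyperk\"ahler cone metric with locally bounded potential, and almost every trajectory of each Reeb field is complete. Nevertheless $z_1$ has weight $1/k$. So we must use that the singular locus has complex codimension at least two, and we must control two-dimensional families of trajectories.

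We do this with a single function $\beta$, the logarithm of the norm of an ideal defining the singular locus. The codimension condition implies that $\beta$ has finite Dirichlet energy for the Ricci-flat metric (Proposition \ref{prop-energy}). A Laplacian estimate implies that $e^{B\beta}$ is Lipschitz for some $B>0$ (Proposition \ref{prop-tame}). On a flat disc these two properties prevent $\beta$ from tending to $-\infty$ at a boundary point. It follows that almost every flat holomorphic disc tangent to the quaternionic orbits extends to an entire line (Theorem \ref{thm-lines}). Regular functions restrict to polynomials on these lines, and this forces their weights to be integers.

The same two estimates give the Bochner principle (Theorem \ref{thm-Bochner}), so we need no structure theory for the metric completion. The following table summarizes their roles.

\renewcommand{\arraystretch}{1.4}
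\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Estimate & Bochner principle & Completeness of lines\\
\hline
$\int|\nabla\beta|^2<\infty$ & cut-off functions & $|\beta|\lesssim|\log{\rm dist}|^{1/2}$ on rays\\
\hline
polynomial bounds & $\log^+|\sigma|\lesssim 1+|\beta|$ & $|\beta|\gtrsim|\log{\rm dist}|$\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Some notations}

A Fano cone $(Y,\xi)$ consists of an affine klt variety $Y=\Spec R$, an effective action of a torus $\bT$ with character lattice $\Lambda$, and a vector $\xi\in{\rm Hom}(\Lambda,\bR)$. We require that the weight decomposition $R=\bigoplus_\alpha R_\alpha$ satisfies $R_0=\bC$, and that $\la\alpha,\xi\ra>0$ whenever $\alpha\neq0$ and $R_\alpha\neq0$. The vertex is denoted by $o$. We assume $N=\dim Y\ge2$ and set
\[
d=N-1,\qquad \Sigma={\rm Sing}(Y)\cup\{o\},\qquad Y^\circ=Y\setminus\Sigma .
\]
Since $Y$ is normal, $\Sigma$ has codimension at least two.

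A \emph{form} on a normal variety means an algebraic differential form on its regular locus. A form on $Y$ is \emph{homogeneous} if it is a $\bT$-eigenvector. If its character is $\alpha$, its \emph{weight} is $\la\alpha,\xi\ra$.

All the cones in this paper have a nowhere vanishing $N$-form $\Omega$. The units of $R$ are constants, so $\Omega$ is unique up to a scalar and hence homogeneous. Its weight is the log discrepancy $A_Y(\xi)$. We call $(Y,\xi)$ a \emph{normalized Gorenstein cone} if $\Omega$ exists and has weight $N$. Such a cone has canonical singularities.

The letters $B,C$ denote positive constants that may change from line to line.

\subsection{Stable degenerations}

We collect the algebraic results that we need.

\begin{thm}\label{thm-SD}
Let $x\in X$ be a closed point of an affine klt variety.
\begin{enumerate}
\item {\rm(\cite{Blu18,Xu20,XZ21,XZ25,LX18})} The normalized volume has a minimizer $v$, unique up to rescaling. It is quasi-monomial and $\gr_v\mathcal{O}_{X,x}$ is finitely generated. Let $\Lambda$ be its value group and $\xi:\Lambda\hookrightarrow\bR$ the inclusion. Then $(X_0,\xi)$ is a K-semistable Fano cone with $A_{X_0}(\xi)=A_X(v)$.
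\item {\rm(\cite{LX18})} For every rational $\xi'$ sufficiently close to $\xi$ there is a flat $\bC^*$-equivariant affine degeneration of $X$ to $X_0$ whose induced action on $X_0$ is generated by a positive multiple of $\xi'$. It is given by the extended Rees algebra of a Koll\'ar component approximating $v$.
\item {\rm(\cite{LWX21})} There is a $\bT$-equivariant special test configuration of $(X_0,\xi)$ whose central fibre $(Y,\xi)$ is a K-polystable Fano cone. This central fibre is unique.
\item {\rm(\cite{Blu18,LX20})} If $v$ has rational rank one, then it is a multiple of $\ord_E$ for a Koll\'ar component $E$.
\end{enumerate}
\end{thm}

By flatness, the weight spaces of the coordinate rings of $X_0$ and $Y$ have the same dimensions.

\subsection{Ricci-flat K\"ahler cone metrics}

Let $(Y,\xi)$ be a normalized Gorenstein cone. Let $Z$ be the holomorphic vector field with $Zf=\lambda f$ for $f$ of weight $\lambda$. Its flow is an action of $\bC$ that we write as $e^{s\xi}$.

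\begin{thm}\label{thm-metric}
If $(Y,\xi)$ is K-polystable, there is a function $\vphi:Y\setminus\{o\}\to\bR_{>0}$ such that:
\begin{enumerate}
\item $\log\vphi$ is locally bounded and plurisubharmonic, and $\vphi(e^{s\xi}y)=|e^s|^2\vphi(y)$ for $s\in\bC$;
\item $\vphi$ is smooth on $Y^\circ$, where $(\ddb\vphi)^N=c\,i^{N^2}\Omega\wedge\bar\Omega$ for a constant $c>0$.
\end{enumerate}
\end{thm}

For isolated singularities this is due to Collins-Sz\'ekelyhidi \cite{CS19}. The general existence statement is due to Li \cite{Li21}, based on \cite{HL23,BLXZ23}. For smoothness on the whole regular locus see Nghiem \cite{Ngh23}.

Let $g$ be the Ricci-flat metric on $Y^\circ$ with K\"ahler form $\frac12\ddb\vphi$, and let $I$ be the complex structure. The identity $Z\vphi=\vphi$ shows that the real Euler field $e=Z+\bar Z$ satisfies
\begin{equation}\label{eq-euler}
\nabla e={\rm Id},\qquad |e|^2=\vphi,\qquad \nabla^2\vphi=2g .
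\end{equation}
So $(Y^\circ,g)$ is the Riemannian cone with radius $r=\sqrt\vphi$ over the connected, possibly incomplete, manifold
\[
S=\{\vphi=1\}\cap Y^\circ .
\]

\subsection{Transverse geometry on a resolution}\label{sec-transverse}

Embed $Y\subset\bC^m$ by homogeneous generators $z_j$ of weights $\lambda_j>0$. Define a smooth function $\vphi_0>0$ on $\bC^m\setminus\{0\}$ by
\[
\sum_j|z_j|^2\vphi_0^{-\lambda_j}=1 .
\]
This is the squared radius of the weighted Sasaki sphere (see \cite{BG08}). It has the same homogeneity as $\vphi$, and $\theta=\ddb\log\vphi_0$ is semipositive with kernel $\bC Z$. The function
\[
u=\log(\vphi/\vphi_0)
\]
is invariant under $e^{s\xi}$, and hence bounded.

By equivariant resolution of singularities there is a homogeneous ideal $\fa\subset R$ with zero set $\Sigma$ whose blowup $\pi:\tilde Y\to Y\setminus\{o\}$ is smooth. Write $\fa\cdot\mathcal{O}_{\tilde Y}=\mathcal{O}(-D)$. Choose homogeneous generators $a_j$ of $\fa$, of weights $\nu_j$, and set
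\begin{equation}
\beta=\log\sum_j|a_j|^2\vphi_0^{-\nu_j}.
\end{equation}
This function is invariant under $e^{s\xi}$. After scaling the $a_j$ we have $\beta\le0$. Note that $e^\beta$ is smooth on $\tilde Y$, and that the sets
\begin{equation}\label{eq-compact}
\{\beta\ge-k,\ k^{-1}\le\vphi\le k\},\qquad k\ge1,
\end{equation}
are compact subsets of $Y^\circ$.

The field $Z$ has no zeros on $\tilde Y$, so there are local coordinates $(y_0,y_1,\dots,y_d)$ with $Z=\partial_{y_0}$. A function, form or current is \emph{basic} if it is locally pulled back from the slice with coordinates $(y_1,\dots,y_d)$. Positivity, traces and curvature of basic $(1,1)$-forms refer to these slices.

The hypersurface $\tilde S=\{\vphi_0=1\}\subset\tilde Y$ is a compact manifold. Let $\eta$ be the multiple of $d^c\log\vphi_0$ that equals $1$ on the Reeb field $Ie$. For a basic form or current $\Theta$ of degree $2d$ we write
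\[
\int\Theta:=\int_{\tilde S}\Theta\wedge\eta .
\]
Since $d\eta$ is basic, $\int d\Theta'=0$ for every basic current $\Theta'$ of degree $2d-1$. So we may integrate by parts.

The form $\ddb\beta$ on $Y^\circ$ extends smoothly to $\tilde Y$. It is the sum of a form bounded below by $-(\max_j\nu_j)\theta$ and a semipositive form. The latter is positive on $\ker d\pi$, because $\pi$ is the blowup of $\fa$. Hence, with $C_0=1+\max_j\nu_j$, the form
\begin{equation}\label{eq-hth}
\hth=C_0\theta+\ddb\beta
\end{equation}
extends to a transverse K\"ahler form on $\tilde Y$, and $\hth\ge\theta$. As currents on $\tilde Y$ we have $\ddb\beta=\hth-C_0\theta+2\pi[D]$.

Set $\kappa=\ddb\log\vphi=\theta+\ddb u$. Contracting the equation in Theorem \ref{thm-metric} with $Z$ and $\bar Z$ gives
\begin{equation}\label{eq-MA}
\kappa^d=e^{\psi-Nu}\,\hth^d\qquad\text{on }Y^\circ .
\end{equation}
Here $\psi$ is basic. Since $\Omega$ extends to $\tilde Y$, locally $\psi$ is the sum of a smooth function and $\log|h|^2$, where $h$ is holomorphic and vanishes only along $D$. In particular $e^\psi$ is smooth, and on $Y^\circ$
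\begin{equation}\label{eq-psi}
\ddb\psi\ge-C\hth,\qquad \psi\ge B\beta-C .
\end{equation}
Because $u$ is bounded, the powers of $\kappa$ are defined on $\tilde Y$ in the sense of Bedford-Taylor \cite{BT82}, and $\kappa^d$ puts no mass on $D$. Integration by parts gives
\begin{equation}\label{eq-mass}
\int e^{\psi-Nu}\,\hth^d=\int\kappa^d=\int\theta^d .
\end{equation}

\section{Two estimates near the singular locus}

In this section and the next, $(Y,\xi)$ is any K-polystable normalized Gorenstein cone.

\subsection{Finiteness of energy}

The first estimate depends on the codimension of $\Sigma$.

\begin{prop}\label{prop-energy}
We have $\displaystyle\int_S|\nabla\beta|_g^2\,d\vol_S<+\infty$.
\end{prop}

\begin{proof}
Up to a positive constant, the integral is that of the basic form $i\partial\beta\wedge\db\beta\wedge\kappa^{d-1}$ over $\tilde S\setminus D$.

Let $\tau_k$ be a smooth convex function with $0\le\tau_k'\le1$ which is constant near $-\infty$ and equals the identity on $[-k,0]$. Then $\beta_k=\tau_k(\beta)$ is smooth on $\tilde Y$ and $\beta\le\beta_k\le0$. By \eqref{eq-hth},
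\[
\theta_k:=C_0\theta+\ddb\beta_k
=\tau_k'\,\hth+(1-\tau_k')C_0\theta+\tau_k''\,i\partial\beta\wedge\db\beta\ge0 .
\]
For $0\le j\le d-1$ set
\[
Q_j(k)=\int i\partial\beta_k\wedge\db\beta_k\wedge\kappa^j\wedge\theta^{d-1-j}.
\]
It suffices to bound $Q_{d-1}(k)$ independently of $k$.

On a slice, $\theta$ is pulled back by $\pi$, and the image of $D$ has dimension at most $d-2$. Therefore $[D]\wedge\theta^{d-1}=0$. Using $(\tau_k')^2\le\tau_k'$ we get
\[
Q_0(k)\le\int i\partial\beta_k\wedge\db\beta\wedge\theta^{d-1}
=-\int\beta_k\,(\hth-C_0\theta)\wedge\theta^{d-1}
\le\int|\beta|\,\hth^d<+\infty .
\]
For $j\ge1$, put $\Theta=\kappa^{j-1}\wedge\theta^{d-1-j}$. Then
\[
Q_j(k)-Q_{j-1}(k)=\int i\partial\beta_k\wedge\db\beta_k\wedge\ddb(u\,\Theta)
=-\int u\,(\theta_k-C_0\theta)^2\wedge\Theta .
\]
The absolute value of the last integral is at most
\[
\|u\|_\infty\int(\theta_k+C_0\theta)^2\wedge\Theta=4C_0^2\,\|u\|_\infty\int\theta^d .
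\]
Summing over $j$ gives the required bound.
\end{proof}

\subsection{Polynomial bounds}

We call a nonnegative function on $S$ \emph{tame} if it is at most $Ce^{-B\beta}$ for some $B$ and $C$. The following Laplacian estimate is of a standard type. We need its global form, so we prove it in Appendix \ref{sec-app}.

\begin{lem}\label{lem-lap}
The function $\tr_{\hth}\,\kappa$ is tame.
\end{lem}

\begin{prop}\label{prop-tame}
\begin{enumerate}
\item There is $B>0$ such that $e^{B\beta}$ has bounded $g$-gradient on $\{\vphi\ge1\}\cap Y^\circ$.
\item For any $p$-form $\sigma$ on $Y$, the function $|\sigma|_g$ is tame.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem-lap}, \eqref{eq-MA} and \eqref{eq-psi}, we have
\begin{equation}\label{eq-twosided}
C^{-1}e^{B\beta}\,\hth\le\kappa\le Ce^{-B\beta}\,\hth .
\end{equation}
On $S$, the $g$-norm of a $(1,0)$-form that annihilates $Z$ is a constant multiple of its $\kappa$-norm. The function $e^\beta$ is basic and smooth on $\tilde Y$, so $|\partial\beta|_{\hth}\le Ce^{-\beta}$. By \eqref{eq-twosided}, $|\nabla\beta|_g$ is tame. This proves the first statement on $S$, and the case $\vphi\ge1$ follows by scaling.

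Next we show that $|\partial u|_g$ is tame. Cover $\tilde S$ by finitely many coordinate boxes. Since $e^\beta$ is Lipschitz on the slices, there is $c>0$ such that $\beta\ge\beta(y)-1$ on the slice ball of radius $\delta=ce^{\beta(y)}$ around any point $y\notin D$. The interior gradient estimate for the Poisson equation on this ball gives
\[
|\partial u|_{\hth}(y)\le C\left(\delta^{-1}\|u\|_\infty+\delta\sup|\tr_{\hth}(\kappa-\theta)|\right).
\]
The claim follows from \eqref{eq-twosided}.

Now write
\[
dz_j=(dz_j-\lambda_jz_j\,\partial\log\vphi_0)-\lambda_jz_j\,\partial u+\lambda_jz_j\,\partial\log\vphi .
\]
The first term $\zeta$ annihilates $Z$. Since $S$ is relatively compact in $\bC^m\setminus\{0\}$, we have $i\zeta\wedge\bar\zeta\le C\theta\le C\hth$ on $S$. The last term is bounded on $S$ by \eqref{eq-euler}. So $|dz_j|_g$ is tame.

Finally, the cokernel of $\Omega_Y^p\to(\Omega^p_Y)^{**}$ is supported in $\Sigma$. So there is $l$ such that each $a_j^l\sigma$ is a combination of wedge products of the $dz_k$ with polynomial coefficients. Hence $|\sigma|_g$ is tame.
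\end{proof}

\section{A Bochner principle on singular cones}

For singular projective K\"ahler-Einstein varieties, results of the following kind were proved in \cite{GGK19,DGP24}. Here the Reeb field may be irrational.

\begin{thm}\label{thm-Bochner}
Let $\sigma\neq0$ be a homogeneous $p$-form of weight $w$ on a K-polystable normalized Gorenstein cone. Then $w\ge p$. If $w=p$, then $\sigma$ is parallel on $Y^\circ$.
\end{thm}

\begin{proof}
Assume $w\le p$. Let $\Delta$ be the trace of $\ddb$ with respect to $\ddb\vphi$, and take norms with respect to the same form. Since $g$ is Ricci-flat, $\Delta|\sigma|^2=|\nabla\sigma|^2$. So $\Delta\log|\sigma|^2\ge0$ where $\sigma\neq0$.

The function $h=|\sigma|^2\vphi^{p-w}$ is invariant under $e^{s\xi}$. Where it is positive,
\begin{equation}\label{eq-logh}
\Delta\log h\ge(p-w)\,\frac{N-1}{\vphi}\ge0 .
\end{equation}
Hence $U=\log(1+h)$ is a smooth nonnegative subharmonic function on $S$. By Proposition \ref{prop-tame} we have $U\le C(1+|\beta|)$.

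Let $\chi$ be a smooth function equal to $1$ on $[-1,0]$ and to $0$ on $(-\infty,-2]$. Then $\chi_k=\chi(\beta/k)$ has compact support in $S$. On the support of $\nabla\chi_k$ we have $U\le Ck$ and $|\nabla\chi_k|\le C|\nabla\beta|/k$. Multiplying $\Delta U\ge0$ by $\chi_k^2U$ and integrating by parts, we get
\[
\int_S\chi_k^2\,|\nabla U|^2\le4\int_SU^2|\nabla\chi_k|^2\le C\int_{S\cap\{\beta\le-k\}}|\nabla\beta|^2 .
\]
The right side tends to zero by Proposition \ref{prop-energy}. So $h$ is a positive constant, and \eqref{eq-logh} gives $w=p$. Then $|\sigma|^2$ is constant, and $|\nabla\sigma|^2=\Delta|\sigma|^2=0$.
\end{proof}

\section{Initial term degeneration of symplectic forms}

Let $x\in X$ be a symplectic singularity with $X$ affine and $N=2n$. It is klt by \cite{Bea00}. Let $v$, $(X_0,\xi)$ and $(Y,\xi)$ be as in Theorem \ref{thm-SD}, with $A_X(v)=2n$.

Consider one of the degenerations $\cX\to\bC_t$ in parts 2 and 3 of that theorem. Its central fibre $\cX_0$ is normal and irreducible, and over $\bC^*$ it is a product. A nonzero $p$-form $\sigma$ on the general fibre defines a relative form over $\bC^*$.

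There is a unique integer $\ell(\sigma)$ such that $t^{-\ell(\sigma)}\sigma$ is regular at the generic point of $\cX_0$ and has nonzero restriction $\bin(\sigma)$ to $\cX_0$. This relative form is regular in codimension one on the smooth locus of $\cX\to\bC$, and hence on all of that locus. We get the following properties.
\begin{itemize}
\item $\bin(\sigma)$ is a form on $\cX_0$ of $\bC^*$-weight $\ell(\sigma)$. If the degeneration is $\bT$-equivariant and $\sigma$ is homogeneous, then $\bin(\sigma)$ has the same $\bT$-character as $\sigma$.
\item If $\sigma^k\neq0$, then $\ell(\sigma^k)\ge k\ell(\sigma)$. In case of equality, $\bin(\sigma^k)=\bin(\sigma)^k$.
\item If $\sigma$ is a nowhere vanishing $N$-form, then so is $\bin(\sigma)$. Indeed, $t^{-\ell(\sigma)}\sigma$ is a section of a line bundle with no divisorial zeros.
\end{itemize}
Applying the last property to $\omega^n$, we see that $X_0$ and $Y$ are normalized Gorenstein cones. Applying the first property to the degeneration of $X_0$ to $Y$, we get from Theorem \ref{thm-Bochner}:
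\begin{equation}\label{eq-weight}
\text{every nonzero homogeneous $p$-form on $X_0$ has weight at least $p$.}
\end{equation}

The fact that $X_0$ is symplectic is due to \cite{XZ26b}, and to \cite{NO25} in their setting. We deduce the version that we need from \eqref{eq-weight}.

\begin{prop}\label{prop-X0}
The cone $X_0$ has a homogeneous symplectic form $\omega_0$ of weight $2$, which is an initial term of $\omega$. In particular, $2$ belongs to the value group of $v$.
\end{prop}

\begin{proof}
Let $\alpha_0$ be the character of the nowhere vanishing $N$-form on $X_0$, so that $\la\alpha_0,\xi\ra=2n$. Take a rational $\xi'$ close to $\xi$, and let $\omega_0=\bin(\omega)$ for the corresponding degeneration. Since $n\ell(\omega)\le\ell(\omega^n)$, every character $\alpha$ occurring in $\omega_0$ satisfies
\begin{equation}\label{eq-alpha}
\la n\alpha-\alpha_0,\xi'\ra\le0 .
\end{equation}

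The $2$-forms on $X_0$ form a finitely generated graded module. So only finitely many of its characters can satisfy \eqref{eq-alpha} as $\xi'$ ranges over a small neighborhood of $\xi$. For $\xi'$ close enough to $\xi$, we conclude that \eqref{eq-alpha} implies $\la n\alpha-\alpha_0,\xi\ra\le0$. The reverse inequality holds by \eqref{eq-weight}. Because $\xi:\Lambda\to\bR$ is injective, we get $n\alpha=\alpha_0$.

So $\omega_0$ is homogeneous of weight $2$, and $n\ell(\omega)=\ell(\omega^n)$. Hence $\omega_0^n=\bin(\omega^n)$ vanishes nowhere. Finally $\omega_0$ is closed because $\omega$ is closed.
\end{proof}

In the second degeneration, the initial term of $\omega_0$ may be degenerate. This happens even for a product test configuration of $\bC^2\times\bC^2$. We therefore use all the powers of $\omega_0$.

\begin{prop}\label{prop-HK}
The metric $g$ on $Y^\circ$ is hyperk\"ahler: there are parallel orthogonal complex structures $J$ and $K=IJ=-JI$.
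\end{prop}

\begin{proof}
For $0\le k\le n$, the $2k$-form $\sigma_k=\bin(\omega_0^k)$ on $Y$ has weight $2k$. So it is parallel by Theorem \ref{thm-Bochner}.

The local ring of the test configuration at the generic point of $Y$ is a discrete valuation ring with uniformizer $t$. In a suitable basis $\{\zeta_a,\zeta_a'\}$ of the relative $1$-forms over this ring, we have
\[
\omega_0=\sum_{a=1}^nt^{c_a}\,\zeta_a\wedge\zeta_a',\qquad c_1\le\dots\le c_n .
\]
Let $0=k_0<k_1<\dots<k_s=n$ be such that the ranges $k_j<a\le k_{j+1}$ are the maximal ones on which $c_a$ is constant. At a general point $y\in Y^\circ$ we have, up to nonzero constants,
\[
\sigma_{k_j}=\bigwedge_{a\le k_j}\zeta_a\wedge\zeta_a',\qquad
\sigma_{k_j+1}=\sigma_{k_j}\wedge\rho_j,\qquad
\rho_j=\sum_{k_j<a\le k_{j+1}}\zeta_a\wedge\zeta_a' .
\]

The holonomy group at $y$ fixes every $\sigma_k$. So it preserves the subspace $W_j\subset T_y^*Y$ spanned by the $\zeta_a,\zeta_a'$ with $a\le k_j$. It also fixes the non-degenerate class of $\rho_j$ in $\bigwedge^2(W_{j+1}/W_j)$. Since the holonomy is unitary, the orthogonal splitting of the flag $W_\bullet$ is invariant. Adding the classes of the $\rho_j$ by means of this splitting gives an invariant non-degenerate $(2,0)$-form at $y$. It extends to a parallel $(2,0)$-form $\omega_Y$ on $Y^\circ$.

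Define $P$ by ${\rm Re}\,\omega_Y=g(P\,\cdot,\cdot)$. Then $P$ is parallel, skew-symmetric and invertible, and it anticommutes with $I$. We take $J=P(-P^2)^{-1/2}$.
\end{proof}

\section{Completeness of flat lines and integrality of weights}

In this section $(Y,\xi)$ is a K-polystable normalized Gorenstein cone whose metric is hyperk\"ahler. The quaternions $\bH$ act on the tangent bundle through $I,J,K$.

\subsection{Flat holomorphic discs}

We first recall some local facts on hyperk\"ahler cones (see \cite{Swa91,BG08}). By \eqref{eq-euler} we have $\nabla(qe)=q$ for $q\in\bH$. So $Ie,Je,Ke$ are Killing fields tangent to $S$, and they span a Lie algebra isomorphic to $\mathfrak{sp}(1)$. The same identity shows that the distribution $\cD=\bH e$ is integrable with totally geodesic leaves. The curvature annihilates $e$ and commutes with $\bH$, so the leaves are flat.

Fix $y\in S$. The exponential map identifies the leaf near $y$ with a neighborhood of $1$ in $\bH$. Under this identification $e$ is the position vector field, and $I,J,K$ are left multiplication by ${\bf i},{\bf j},{\bf k}$. Write a quaternion as $z+t{\bf j}$ with $z,t\in\bC$. Then $(z,t)$ are $I$-holomorphic coordinates on the leaf. The $(1,0)$-part of $Je$ is
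\begin{equation}\label{eq-F}
F=\tfrac12(Je-iKe)=\bar z\,\partial_t-\bar t\,\partial_z .
\end{equation}
With $H=Z-\bar Z$ we have $[H,F]=-2F$ and $[\bar F,F]=-H$. If $f\in R$ is homogeneous of weight $\lambda$, then $\bar Ff=0$ and $Hf=\lambda f$. By induction,
\begin{equation}\label{eq-sl2}
\bar FF^kf=-k(\lambda-k+1)\,F^{k-1}f .
\end{equation}

Now define
\[
\gamma_y(t)=\exp_y(t\cdot Je),
\]
where $t\in\bC$ acts through $I$. Its domain is an open star-shaped subset of $\bC$. The leaf is a flat, totally geodesic complex submanifold, so $\gamma_y$ is a holomorphic isometric immersion. Near $t=0$ it is the line $1+t{\bf j}$. The coefficients in \eqref{eq-F} are antiholomorphic, and therefore
\begin{equation}\label{eq-taylor}
(f\circ\gamma_y)^{(k)}(0)=(F^kf)(y).
\end{equation}

Write $t=|t|(a+bi)$ and $q=aJ+bK$, and let $\Phi^q_s$ be the local flow of $qe$. Its trajectories on $S$ are unit speed geodesics. By the description of geodesics in a cone,
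\begin{equation}\label{eq-flow}
\gamma_y(t)=\sqrt{1+|t|^2}\cdot\Phi^q_{\arctan|t|}(y),
\end{equation}
where the dot denotes dilation. Each side is defined exactly when the other is.

\begin{thm}\label{thm-lines}
For almost every $y\in S$, the map $\gamma_y$ is defined on all of $\bC$.
\end{thm}

\begin{proof}
Let $\varrho(y)\in(0,+\infty]$ be the radius of the largest open disc centered at $0$ on which $\gamma_y$ is defined. This function is lower semicontinuous, hence measurable. Set $b_y=\beta\circ\gamma_y$.

\smallskip
{\it Step 1:} We show that $b_y$ has finite energy on bounded discs, for almost every $y$.

For fixed $t$, the map $\Psi_t=\Phi^q_{\arctan|t|}$ is a time map of a Killing field. So it is injective and volume preserving on its domain in $S$. Since $\beta$ is invariant under dilations, \eqref{eq-flow} gives $|\nabla b_y|(t)\le|\nabla\beta|_g(\Psi_t(y))$. By Fubini's theorem and Proposition \ref{prop-energy}, for every integer $k\ge1$,
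\[
\int_S\int_{|t|<\min\{\varrho(y),k\}}|\nabla b_y|^2\,dA(t)\,d\vol_S(y)
\le\pi k^2\int_S|\nabla\beta|_g^2\,d\vol_S<+\infty .
\]
So for almost every $y$ the inner integral is finite for all $k$. Fix such a point $y$ and suppose that $\varrho=\varrho(y)<+\infty$. Then $b_y$ has finite energy on $\mathbb{D}=\{|t|<\varrho\}$.

\smallskip
{\it Step 2:} We show that $b_y$ has at least a logarithmic pole at a boundary point.

By maximality of $\varrho$, some $t_0\in\partial\mathbb{D}$ is not in the domain of $\gamma_y$. As $s\uparrow1$, the geodesic $\gamma_y(st_0)$ leaves every compact subset of $Y^\circ$. Along it we have $1\le\vphi\le1+\varrho^2$. Since the sets \eqref{eq-compact} are compact, $b_y(st_0)\to-\infty$.

By Proposition \ref{prop-tame}, $e^{Bb_y}$ has bounded gradient on the convex set $\mathbb{D}$. So it is Lipschitz there, with limit zero at $t_0$. This gives
\begin{equation}\label{eq-pole}
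b_y(t)\le B^{-1}\log|t-t_0|+C\qquad\text{for all }t\in\mathbb{D}.
\end{equation}

\smallskip
{\it Step 3:} Choose a small sector in $\mathbb{D}$ with apex $t_0$, and use polar coordinates $(s,\vartheta)$ on it, with $0<s\le s_0$. By Step 1, the integral $\int_0^{s_0}|\partial_sb_y|^2s\,ds$ is finite for almost every $\vartheta$. For such $\vartheta$, the Cauchy-Schwarz inequality gives
\[
|b_y(s,\vartheta)-b_y(s_0,\vartheta)|\le C_\vartheta\sqrt{\log(s_0/s)} .
\]
As $s\to0$ this contradicts \eqref{eq-pole}.
\end{proof}

\subsection{Integrality and the $\Sp(1)$-action}

\begin{prop}\label{prop-integer}
Every nonzero homogeneous $f\in R$ has integer weight $\lambda$. The functions $f,Ff,\dots,F^\lambda f$ span a space of smooth functions on $Y^\circ$ that is invariant under $Ie$, $Je$ and $Ke$.
\end{prop}

\begin{proof}
Since $u$ is bounded, $|f|\le C\vphi^{\lambda/2}$. By Theorem \ref{thm-lines} and \eqref{eq-flow}, for almost every $y\in S$ the function $f\circ\gamma_y$ is entire and satisfies
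\[
|f(\gamma_y(t))|\le C(1+|t|^2)^{\lambda/2}.
\]
So it is a polynomial of degree at most $\lambda$. By \eqref{eq-taylor}, $F^kf$ vanishes almost everywhere on $S$ for every integer $k>\lambda$. By continuity and homogeneity it vanishes on $Y^\circ$.

Let $k\ge1$ be minimal with $F^kf\equiv0$. Then \eqref{eq-sl2} gives $\lambda=k-1$. The invariance of the span follows from \eqref{eq-sl2} and $[H,F]=-2F$.
\end{proof}

The finite-dimensional spaces just found allow us to pass from almost every trajectory to every trajectory.

\begin{prop}\label{prop-action}
The fields $Ie,Je,Ke$ are complete on $Y^\circ$, and they generate an isometric action of $\Sp(1)$.
\end{prop}

\begin{proof}
The field $Ie$ is complete, since it comes from the torus action. Let $\Phi_s$ be the local flow of $Je$ and fix $|s|<\pi/2$. By Theorem \ref{thm-lines} and \eqref{eq-flow}, the domain $U_s$ of $\Phi_s$ is an open subset of $Y^\circ$ of full measure.

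By Proposition \ref{prop-integer}, each coordinate $z_j$ lies in a finite-dimensional space of smooth functions that is invariant under $Je$. Exponentiating $Je$ on these spaces gives a smooth map
\[
P_s=\big(\exp(s\,Je)z_1,\dots,\exp(s\,Je)z_m\big):Y^\circ\to\bC^m .
\]
It depends continuously on $s$ and agrees with $\Phi_s$ on $U_s$. On $U_s$ we have $\vphi\circ P_s=\vphi$. Since $u$ is bounded, continuity shows that $P_s$ takes values in $Y\setminus\{o\}$.

The Lie derivative along $Je$ acts on the span of $I$ and $K$ as a rotation of angular speed $2$. So $I_s=\Phi_s^*I$ is a constant linear combination of $I$ and $K$, and it is a parallel complex structure defined on all of $Y^\circ$. By continuity, $P_s:(Y^\circ,I_s)\to Y$ is holomorphic.

The plurisubharmonic functions $\vphi\circ P_s$ and $\vphi$ agree almost everywhere, so they agree everywhere. By \eqref{eq-euler}, $\vphi$ is strictly plurisubharmonic for $I_s$. Hence no fibre of $P_s$ contains a curve, and $P_s$ is locally a finite branched covering. Its local degree is one, because it is injective on the dense open set $U_s$. Since $Y$ is normal, $P_s$ is a local biholomorphism. In particular $P_s(Y^\circ)\subset Y^\circ$.

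Thus, for every $y\in Y^\circ$, the path $s\mapsto P_s(y)$ stays in $Y^\circ$ for $|s|<\pi/2$. The trajectory of $y$ coincides with this path as long as it exists, so it exists for all $|s|<\pi/2$. Therefore $Je$ is complete. The same argument applies to $Ke$. By Palais' theorem \cite{Pal57}, a finite-dimensional Lie algebra generated by complete vector fields integrates to an action of the corresponding simply connected group, which here is $\Sp(1)$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm-HK}]
This follows from Proposition \ref{prop-HK} and Proposition \ref{prop-action}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The values of $v$ on $\mathcal{O}_{X,x}\setminus\{0\}$ are the weights of the homogeneous functions on $X_0$. These are also the weights of the homogeneous functions on $Y$. By Proposition \ref{prop-HK} and Proposition \ref{prop-integer} they are integers.

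So the value group of $v$ is a subgroup of $\bZ$, and it contains $2$ by Proposition \ref{prop-X0}. It therefore equals $\frac2w\bZ$ with $w\in\{1,2\}$. By part 4 of Theorem \ref{thm-SD}, $v=\frac2w\ord_E$ for a Koll\'ar component $E$. Hence $A_X(E)=\frac w2A_X(v)=wn$, and $\omega_0$ has weight $w$ for the grading by $\ord_E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The local volume equals $A_X(E)^{2n}\,(-E|_E)^{2n-1}$, which is rational. This proves part 1.

The variety $X_0$ is the orbifold cone over $E$. Contracting $\omega_0$ with the Euler field gives a contact structure on the orbifold $E$, as in \cite{Nam13}. This proves part 2.

For part 3, the element ${\bf j}\in\Sp(1)$ acts antiholomorphically on $(Y^\circ,I)$ and commutes with dilations. If $f$ is a regular function on $Y$ of weight $k$, then $\overline{f\circ{\bf j}}$ is holomorphic on $Y^\circ$ and homogeneous of degree $k$. It extends to $Y$ by normality, and it is algebraic because it is homogeneous. We get an antilinear map of the weight $k$ space to itself. Since ${\bf j}^2=\exp(\pi{\bf i})$ in $\Sp(1)$, its square is $(-1)^k$. For odd $k$ this is a quaternionic structure, so the dimension is even. The weight spaces of $X_0$ have the same dimensions as those of $Y$.

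Finally, suppose that the symplectic form degenerates to a symplectic form on the stable degeneration. Then the germs $x\in X$ and $o\in X_0$ are formally isomorphic by \cite{NO25} (see also \cite[section 3.1]{XZ26a} and \cite{XZ26b}). The hypothesis holds by Proposition \ref{prop-X0}, so part 4 follows from Theorem \ref{thm-main}.
\end{proof}

\appendix

\section{Appendix: The Laplacian estimate}\label{sec-app}

We prove Lemma \ref{lem-lap}, with the notations of section \ref{sec-transverse}. The method is the Aubin-Yau estimate, combined with Tsuji's barrier \cite{Tsu88} and P\u{a}un's treatment of quasi-plurisubharmonic densities \cite{Pau08}. See also \cite[Appendix B]{BBEGZ}, and \cite{Ngh23} for the conical setting. All constants below are independent of $\ep$.

\smallskip
{\it Step 1:} We set up approximate equations.

For $0<\ep\le1$, let $u_\ep$ be a regularized maximum of $u+\ep\beta$ and $-\|u\|_\infty-1$, with a small fixed regularization parameter. It is constant near $D$, so it is a smooth basic function on $\tilde Y$. It satisfies
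\[
|u_\ep|\le C,\qquad u_\ep\ge u+\ep\beta,\qquad
\alpha_\ep:=(1+C_0)\hth+\ddb u_\ep\ge0,
\]
and $u_\ep\to u$ locally uniformly on $Y^\circ$. Set $\psi_\ep=\log(e^\psi+\ep)$. By \eqref{eq-psi}, $\ddb\psi_\ep\ge-C\hth$.

The transverse Aubin-Yau theorem (cf.\ \cite{EK90}) gives a smooth basic function $v_\ep$ with
\begin{equation}\label{eq-approx}
\kappa_\ep:=\theta+\ep\hth+\ddb v_\ep>0,\qquad
\kappa_\ep^d=e^{v_\ep-(N+1)u_\ep+\psi_\ep}\,\hth^d .
\end{equation}
Indeed, the usual continuity method applies without change. The a priori estimates use only the maximum principle on the compact manifold $\tilde S$ and interior estimates on slices. For openness, the transverse Laplacian is the restriction to basic functions of a multiple $\Delta'$ of the Laplacian of a Reeb-invariant metric on $\tilde S$. The operator $\Delta'-1$ is invertible and commutes with the Reeb flow.

\smallskip
{\it Step 2:} Fix $0<\delta\le1/2$. We show that, for $\ep$ small in terms of $\delta$,
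\begin{equation}\label{eq-lower}
v_\ep\ge(1-\delta)u+\frac{\delta}{C_0}\beta+d\log(1-\delta)-\delta\|u\|_\infty .
\end{equation}

The function $v_\ep-(1-\delta)u-\delta\beta/C_0$ tends to $+\infty$ along $D$. So it attains its minimum at a point of $\tilde S\setminus D$. At this point $\kappa_\ep\ge(1-\delta)\kappa+(\delta/C_0)\hth$. If $\ep e^{N\|u\|_\infty}\le(\delta/C_0)^d$, then \eqref{eq-MA} and \eqref{eq-approx} give there
\[
e^{v_\ep-(N+1)u_\ep}(e^\psi+\ep)
\ge(1-\delta)^de^{\psi-Nu}+(\delta/C_0)^d
\ge(1-\delta)^de^{-Nu}(e^\psi+\ep).
\]
So $v_\ep\ge d\log(1-\delta)+u+(N+1)\ep\beta$ at the minimum point. If also $(N+1)\ep\le\delta/C_0$, then $\beta\le0$ shows that the minimum is at least $d\log(1-\delta)-\delta\|u\|_\infty$. This is \eqref{eq-lower}.

\smallskip
{\it Step 3:} We show that $v_\ep\to u$ in $L^1_{\rm loc}(Y^\circ)$.

Let $G_\ep=\kappa_\ep^d/\hth^d$ and $G=e^{\psi-Nu}$. Letting $\ep\to0$ and then $\delta\to0$ in \eqref{eq-lower}, we get $\liminf_{\ep\to0}G_\ep\ge G$ on $Y^\circ$. So $\int(G-G_\ep)_+\,\hth^d\to0$ by dominated convergence. On the other hand, by \eqref{eq-mass},
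\[
\int G_\ep\,\hth^d=\int(\theta+\ep\hth)^d\longrightarrow\int\theta^d=\int G\,\hth^d .
\]
Hence $G_\ep\to G$ in $L^1$, and so $e^{v_\ep}\to e^u$ in $L^1_{\rm loc}(Y^\circ)$. By \eqref{eq-lower} the $v_\ep$ are locally uniformly bounded below on $Y^\circ$, and the claim follows. By Hartogs' lemma, on each compact subset of $Y^\circ$ we also have $v_\ep\le\|u\|_\infty+1$ for small $\ep$.

\smallskip
{\it Step 4:} We estimate $T_\ep=\tr_{\hth}\,\kappa_\ep$.

Write $\Delta_\ep=\tr_{\kappa_\ep}\ddb$. The Aubin-Yau inequality, in Siu's form, is
\[
\Delta_\ep\log T_\ep\ge-\frac{\tr_{\hth}\Ric(\kappa_\ep)}{T_\ep}-C\,\tr_{\kappa_\ep}\hth,
\]
where $C$ depends only on the curvature of $\hth$. By \eqref{eq-approx} we have $-\Ric(\kappa_\ep)\ge-C\hth-(N+1)\alpha_\ep$. Moreover $\tr_{\hth}\,\alpha\le T_\ep\,\tr_{\kappa_\ep}\alpha$ for any semipositive form $\alpha$. So there is $C_1>0$ with
\[
\Delta_\ep\big(\log T_\ep+(N+1)u_\ep\big)\ge-C_1\,\tr_{\kappa_\ep}\hth .
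\]
By \eqref{eq-hth}, on $Y^\circ$ we also have $\Delta_\ep(\beta/C_0-v_\ep)\ge C_0^{-1}\tr_{\kappa_\ep}\hth-d$. Put $A=C_0(C_1+1)\ge1$ and
\[
L_\ep=\log T_\ep+(N+1)u_\ep+A\,(\beta/C_0-v_\ep).
\]
Then $\Delta_\ep L_\ep\ge\tr_{\kappa_\ep}\hth-Ad$.

The function $L_\ep$ tends to $-\infty$ along $D$, so it attains its maximum at a point of $\tilde S\setminus D$. At that point $\tr_{\kappa_\ep}\hth\le Ad$, and therefore
\[
T_\ep\le G_\ep\,(\tr_{\kappa_\ep}\hth)^{d-1}\le Ce^{v_\ep}.
\]
By \eqref{eq-lower} with $\delta=1/2$ we have $v_\ep\ge\beta/C_0-C$. So at the maximum point
\[
L_\ep\le C+(1-A)v_\ep+A\beta/C_0\le C+\beta/C_0\le C .
\]
It follows that $\kappa_\ep\le Ce^{Av_\ep-A\beta/C_0}\,\hth$ on $Y^\circ$. By Step 3 we may let $\ep\to0$ in the sense of currents. We obtain $\kappa\le Ce^{-A\beta/C_0}\,\hth$, which proves Lemma \ref{lem-lap}. \qed

\end{document}
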